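# A PCP Theorem for PLS: It Is Hard to Make Even One Percent of the Players Best-Respond

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finding a pure Nash equilibrium of a congestion game is PLS-complete. We show that this hardness survives when a constant fraction of the players may be ignored. There is an ε > 0 such that it is PLS-complete to find an assignment to a weighted 6-CNF formula in which all but an ε fraction of the variables are locally optimal. Consequently, for every δ > 0, it is PLS-complete to find a profile of a congestion game in which even a δ fraction of the players best-respond. This holds with constantly many strategies per player and constantly many players per resource. For potential games given by circuits we determine the exact threshold: improving on a uniformly random profile by any constant fraction of the players is PLS-complete.

## 1. Introduction

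How far must pure Nash equilibrium be relaxed before it becomes tractable? Say that a player plays a *top-r response* if fewer than r of her m actions are strictly better than her current one. The case r = 1 is best-responding, and the case r = m − 1 is not worst-responding.

Ahunbay, Goldberg, Lock, Mertikopoulos, Pradelski and Tarbush [1] showed that weakening the guarantee does not help as long as it is required of every player. They then required it only of a fraction of the players. For general games given by circuits, random sampling achieves the fraction r/m, and any larger fraction is NP-hard.

That NP-hardness comes from games in which the desired profile may fail to exist. It does not apply to potential games, where a profile satisfying everybody always exists. In these games one could hope that hardness is caused by a few stubborn players, and that 99% of the players can be satisfied efficiently. We show that this is false unless every problem in PLS can be solved efficiently.

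### Previous results

Exact local optimality is PLS-complete for weighted Max-SAT and Max-Cut [10, 15], and so is pure equilibrium in congestion games [9]. Hardness persists for multiplicatively approximate equilibria [17, 14], and for profiles of potential games in which nobody worst-responds [1]. All these results constrain every player. Taking disjoint copies extends them to N^{1−c} exceptions among N players, for any fixed c > 0. To my knowledge, no hardness was known for a constant fraction of exceptions.

For mixed equilibria of general games, the corresponding question is the PCP-for-PPAD conjecture of Babichenko, Papadimitriou and Rubinstein [5]; see also [7]. A proof was announced in September 2026 [12]. It concerns a different class and gives no PLS-hardness, and we do not use it.

### New results

**Theorem 1 (PCP theorem for PLS).** There is a constant ε > 0 such that the following problem is PLS-complete. Given a weighted CNF formula with N variables and at most six literals per clause, find an assignment in which at most εN variables have a flip that increases the satisfied weight.

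An *(m,k)-congestion game* is an explicitly given, unweighted congestion game with nonnegative, nondecreasing delays, in which each player has m strategies and each resource can be used by at most k players. Theorem 1 also holds for (2,6)-congestion games.

**Theorem 2 (congestion games).**

(a) For every δ ∈ (0,1) there are m and k such that it is PLS-complete to find a profile of an (m,k)-congestion game in which at least a δ fraction of the players best-respond.

(b) For every m ≥ 2 there are k and ε_m > 0 such that it is PLS-complete to find a profile of an (m,k)-congestion game in which at most an ε_m fraction of the players worst-respond.

**Theorem 3 (exact threshold).** Fix 1 ≤ r < m and 0 < δ ≤ 1 − r/m. Consider identical-interest games with m actions per player and payoffs given by a circuit. It is PLS-complete to find a profile in which at least an r/m + δ fraction of the players play a top-r response.

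Theorem 3 is tight, because random sampling finds a profile with ⌊rN/m⌋ such players [1]. Theorem 2(b) strengthens the potential-game theorem of [1] in two ways: the games are explicit, and a constant fraction of the players is exempt.

**Scope.** We use "PCP" in the sense of [5]: a solution can be decoded whichever ε fraction of the players is ignored. Our reductions are deterministic and polynomial, but not quasilinear. Payoff comparisons are exact, as in [1]. Each clause or resource involves a constant number of players, but a player takes part in many of them. Theorem 1 remains open for bounded-degree instances and for Max-Cut. Theorem 3 remains open for congestion games.

### Outline of the proof

Standard PLS reductions are fragile for two reasons.

First, an exponentially long improving path is paid for by a few heavy clauses, and ignoring their variables stops it. In Section 3 we replace the objective by many threshold queries, which perform a binary search along every path of a depth-robust graph. The search cannot be consistent at almost all nodes unless some node holds a local optimum.

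Second, ignoring one gate ruins a computation. In Sections 4 and 5 we store a computation as a real vector to which many variables each add a small pseudorandom increment. We evaluate it by least squares. If the vector is wrong, a constant fraction of these variables can improve it.

The ingredients have several sources. Depth-robust graphs come from [8, 16], and searching with faulty answers goes back to [13]. Using a flag to decide whether a computation is binding is Krentel's technique [10]. Our registers use the four-wise independent sketch of [3] and the fourth moment method [6].

## 2. Preliminaries

PLS-completeness refers to polynomial-time many-one reductions between search problems. All our problems are in PLS, since an exact local optimum is a solution. We prove hardness.

**The source problem.** We reduce from Local Max-Cut with nonnegative integer weights, which is PLS-complete [15]. Fix an instance I with n vertices. Let V(c) be the weight of the cut c ∈ {0,1}^n, and choose D ≥ 2 of polynomial size with 0 ≤ V ≤ 2^D − 2. Let S(c) be obtained from c by moving the first vertex whose move increases V. If there is none, put S(c) = c and call c a *solution*.

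A function is *shallow* if we can construct for it, in polynomial time, a fan-in-two circuit of depth O(log |I|). Iterated addition and comparison of integers are shallow. Hence V and S are shallow, as are compositions of constantly many shallow functions.

**Expanders.** A *γ-expander* is a regular bipartite multigraph, with N vertices on each side, in which any two sets of size at least γN on opposite sides are joined by an edge. For every fixed γ > 0 and every N, one can be constructed in time poly(N), with degree depending only on γ. This follows from explicit expander families by powering and the mixing lemma [4, Chapter 21].

**From cost functions to games.** A *k-ary cost* is a function Φ(a) = Σ_A Φ_A(a_A) of action profiles. The sum is over sets A of at most k players, and each Φ_A is an explicit rational table. By shifting and scaling we may assume that the entries are nonnegative integers.

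Such a cost is realized by an (m,k)-congestion game. Create a resource (A,b) for each table entry. Player i ∈ A uses it exactly when a_i = b_i. Its delay is Φ_A(b) at load |A| and zero at smaller loads. Player i then pays Σ_{A∋i} Φ_A(a_A), so a deviation changes her cost by exactly the change in Φ.

When m = 2, we can instead create a clause of weight Φ_A(b) that is violated exactly when a_A = b. It therefore suffices to prove Theorems 1 and 2 for k-ary costs, which all players want to minimize.

## 3. A local search problem that tolerates faults

### 3.1 Depth-robust graphs

The next lemma is a weak form of a theorem of Schnitger [16]. We include a proof.

**Lemma 4.** There are constants d₀ and ρ > 0 with the following property. Given D, one can construct in time poly(D) a directed acyclic graph on T vertices, with in-degrees and out-degrees at most d₀, such that deleting any set of at most ρT vertices leaves a path with D + 1 vertices.

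*Proof.* Put γ = 1/64, ρ = γ², b = 32⌈log₂ D⌉ + 1 and Π = [b] × {0,1}^b.

For each u ∈ {0,1}^b create a *block* with vertices (u,in,π) and (u,out,π), for π ∈ Π. Join its in-vertices to its out-vertices by a γ-expander. For each π = (j,w) and each u with u_j = 0, add the *cross edge* (u,out,π) → (v,in,π), where

$$v=(u_1,\dots,u_{j-1},\,1,\,u_{j+1}\oplus w_{j+1},\dots,u_b\oplus w_b).$$

Cross edges increase u lexicographically, so the graph is acyclic. It has T = 2^{b+1}|Π| vertices and bounded degree. Its T/4 cross edges form a matching.

Suppose that after deleting at most ρT vertices, every path has at most D vertices. The *depth* of a surviving vertex is the number of vertices on the longest surviving path ending there.

Call a block *damaged* if it lost at least γ|Π| vertices, and put λ(u) = 1 for such blocks. For an undamaged block, let λ(u) ∈ [D] be the largest integer such that at least γ|Π| surviving in-vertices have depth at least λ(u). By maximality, fewer than γ|Π| of its in-vertices have depth greater than λ(u). By expansion, fewer than γ|Π| of its out-vertices have depth at most λ(u).

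Call a vertex *exceptional* if it is of one of these two kinds, is deleted, or lies in a damaged block. There are at most γT + γ²T + 2γT ≤ T/16 exceptional vertices. So at least 3/4 of the cross edges have no exceptional endpoint. Each such edge, from block u to block v, satisfies λ(u) < λ(v).

For a uniformly random cross edge, j is uniform and the common prefix p ∈ {0,1}^{j−1} is uniform. Given p, the strings u and v are independent uniform extensions of p0 and p1. Let t_p be the total variation distance between the conditional laws of λ(u) and λ(v). Then Pr[λ(u) < λ(v) | p] ≤ 1/2 + t_p, and hence E t_p ≥ 1/4.

Let X be uniform in {0,1}^b. Pinsker's inequality gives I(λ(X); X_j | X_{<j} = p) ≥ t_p²/2, in nats. By the chain rule,

$$\ln D\ \ge\ H(\lambda(X))=\sum_{j=1}^b I(\lambda(X);X_j\mid X_{<j})\ \ge\ \frac b2\,\mathbb E\,t_p^2\ \ge\ \frac b{32}.$$

This contradicts the choice of b. ∎

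### 3.2 Ranked networks

A *ranked network* has units 1,…,U. In a *configuration* s, each unit i is either *off*, with s_i = 0^{1+ℓ}, or *on* with a *label* a ∈ {0,1}^ℓ, with s_i = (1,a). Unit i *reads* a set Γ(i) of units, which may include i. It has two functions:

- a *test*, which accepts or rejects a label given the states s_j with j ∈ Γ(i) and **j < i**;
- a *proposal*, which computes a label from all the states s_j with j ∈ Γ(i).

A unit is *stable* if it is on and its test accepts its label, or if it is off and its test rejects its proposal.

**Proposition 5.** There are constants Δ and ε₀ > 0 such that from I one can construct, in polynomial time, a ranked network with the following properties.

1. Tests and proposals are shallow, and each unit is read by at most Δ units.
2. A solution of I can be read off any configuration with at most ε₀U unstable units.

*Proof.* Take the graph of Lemma 4 and call its vertices *nodes*. Put γ = ρ/3 and fix a γ-expander between two copies of the node set. The expander neighbours of the left copy of v are the *informants* of v.

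Each node has 3d₀ *query units* followed by one *bracket unit*. Units of different nodes are ordered according to a topological order of the nodes. Thus U = (3d₀+1)T. Labels are padded to a common length.

The label of the bracket unit of v is a pair (lo_v, hi_v) of (D+1)-bit integers, read as (0,0) if the unit is off. The label of a query unit is a cut. We say that the unit *displays* this cut, and that it displays 0^n if it is off.

For each in-neighbour u of v, three query units of v are assigned the *thresholds*

$$\mathrm{lo}_u,\qquad \lfloor(\mathrm{lo}_u+\mathrm{hi}_u)/2\rfloor,\qquad \mathrm{hi}_u .$$

Any remaining query units have threshold 0. The tests and proposals are as follows.

- A query unit of v with threshold θ accepts c if V(c) ≥ θ. It proposes S(c\*), where c\* is the first heaviest cut displayed by a query unit of an informant of v.
- The bracket unit of v proposes, and accepts only, the following pair. Its first entry is the maximum of 0 and the thresholds of the query units of v that are on. Its second entry is the minimum of 2^D and the thresholds of those that are off.

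Tests read only earlier units, and property 1 holds.

Put ε₀ = γ/(3d₀+1) and consider a configuration with at most ε₀U = γT unstable units. Suppose that no displayed cut is a solution.

Let val(v) be the largest weight of a cut displayed at v. Let τ be the least integer such that fewer than γT nodes have val(v) ≥ τ. Then 1 ≤ τ ≤ 2^D − 1, and at least γT nodes have val(v) ≥ τ − 1. Call v *good* if

- all its units are stable,
- val(v) < τ, and
- some informant u of v has val(u) ≥ τ − 1.

Each condition fails for at most γT nodes, the third by expansion. By Lemma 4 there is a path of D + 1 good nodes.

Consider a query unit with threshold θ at a good node v. The cut c\* has weight at least τ − 1 and is not a solution, so the proposal has weight at least τ. If the unit is on, stability gives θ ≤ val(v) < τ. If it is off, its proposal is rejected, so θ > τ. In summary,

$$\text{on}\ \Longrightarrow\ \theta<\tau,\qquad\qquad \text{off}\ \Longrightarrow\ \theta>\tau. \tag{1}$$

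A bracket unit accepts its own proposal, so a stable one is on and holds the prescribed pair. Therefore every good node satisfies

$$0\le \mathrm{lo}_v<\tau<\mathrm{hi}_v\le 2^D. \tag{2}$$

Let u → v be an edge between good nodes. By (1) and (2), the query of v with threshold lo_u is on, and the one with threshold hi_u is off. Whatever the state of the midpoint query,

$$\mathrm{hi}_v-\mathrm{lo}_v\le\lceil(\mathrm{hi}_u-\mathrm{lo}_u)/2\rceil .$$

At the last node of the path we get hi − lo ≤ 1. This contradicts (2), since τ is an integer. ∎

## 4. Registers

Let h₁,…,h_M ∈ {±1}^q be a list such that, for uniformly random j, the coordinates of h_j are uniform and four-wise independent. Such a list of length poly(q) can be constructed in polynomial time [2]. By repeating it, we can take M to be any multiple of that length.

A *register* with resolution R consists of variables x ∈ {±1}^M. Its *content* is

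$$y(x)=\frac1R\sum_{j=1}^M x_jh_j\in\mathbb R^q .$$

A *K-bowl with centre y\** is a function Q(y) = (y−y\*)ᵀG(y−y\*) + const, where G is symmetric with eigenvalues in [1/K, K] and ‖y\*‖ ≤ K. Norms are Euclidean unless marked otherwise.

**Lemma 6.** Let Q be a K-bowl with centre y\*. Let t ≥ 1, η > 0 and R > 20t²qK²/η. Suppose that ‖y(x) − y\*‖ ≥ η. Then there are reals f₁,…,f_M that satisfy, for uniformly random j,

$$\mathbb E f_j^2=1,\qquad \mathbb E f_j^4\le 3,\qquad \mathbb E\,x_jf_j\ge -RK/M,$$

and the following hold.

(a) If x′ differs from x in at most t places and Σ_j (x_j − x′_j)f_j ≥ 1/10, then Q(y(x′)) < Q(y(x)).

(b) If M ≥ 13RK, then at least M/25 single flips of x strictly decrease Q(y(x)).

*Proof.* Write y = y(x) and g = G(y − y\*), so that ‖g‖ ≥ η/K. Put f_j = ⟨g,h_j⟩/‖g‖. The second and fourth moment bounds follow from four-wise independence. Since ⟨g, y − y\*⟩ ≥ 0,

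$$\mathbb E\,x_jf_j=\frac RM\,\frac{\langle g,y\rangle}{\|g\|}\ \ge\ \frac RM\,\frac{\langle g,y^*\rangle}{\|g\|}\ \ge\ -\frac{RK}M .$$

For (a), let d = y(x′) − y. Then ‖d‖ ≤ 2t√q/R, and

$$Q(y+d)-Q(y)=2\langle g,d\rangle+d^{\mathsf T}Gd\ \le\ -\frac{\eta}{5KR}+\frac{4Kt^2q}{R^2}<0 .$$

For (b), put ξ = x_j f_j. Hölder's inequality gives E|ξ| ≥ (Eξ²)^{3/2}/(Eξ⁴)^{1/2} ≥ 1/√3. Hence

$$\mathbb E\max(\xi,0)=\tfrac12(\mathbb E|\xi|+\mathbb E\xi)\ge\tfrac12\left(\tfrac1{\sqrt3}-\tfrac1{13}\right)\ge\tfrac14 .$$

Let p = Pr[ξ ≥ 1/20]. By Cauchy–Schwarz, E max(ξ,0) ≤ 1/20 + √p, so p ≥ 1/25. By (a), flipping any j with x_j f_j ≥ 1/20 decreases Q. ∎

## 5. Proof of Theorem 1

We compile the network of Proposition 5 into a polynomial of degree six in Boolean variables.

### 5.1 The construction

**Branching programs.** Write the test of unit i as a shallow circuit of NAND gates. Its *wires* are its label inputs, its state inputs and its gates. For a wire w, let F_w(s) be the value of w when the test is run on the proposal of i in configuration s.

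The function F_w is shallow. It therefore has a polynomial-size formula, and hence a polynomial-size deterministic branching program. This is an acyclic graph with a start node and an accepting sink. Each non-sink node has two outgoing edges, labelled by complementary literals in a bit of some s_j with j ∈ Γ(i).

For each unit, take the disjoint union of these programs over all its wires. Add isolated nodes so that, for every unit, the total number of nodes and edges is the same number q ≥ 2. These nodes and edges index the coordinates of ℝ^q. We identify each wire w with the accepting sink of its program.

**Parameters.** Put

$$\beta=\frac1{1000q^4},\qquad \eta=8q^3\beta^2,\qquad K=4q^2,\qquad R=\frac{21qK^2}{\eta}.$$

Choose an even register length M ≥ 13RK of polynomial size.

**Variables.** Unit i has 2M variables. Half of them form a register with content y_i ∈ ℝ^q. The other half are 0/1 *flag variables*, and we put

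$$z_i=(\text{number of flag variables equal to }1)-M/2 .$$

The *output* of the unit is

$$o_i=\bigl(z_i,\ (z_i\,y_{i,w})_{w\text{ a label input}}\bigr)\in\mathbb R^{1+\ell}.$$

It is a real-valued version of s_i and has degree two in the variables.

**The test polynomial.** Write y for y_i. For a state input w, write o_w for the corresponding coordinate of the output of an earlier unit. Define

$$P_i=\beta^{-2}\sum_{\text{wires }w}(y_w^2-y_w)^2+\sum_{\text{state inputs }w}(y_w-o_w)^2+\sum_{w=\mathrm{NAND}(a,b)}(y_w-1+y_ay_b)^2+(y_{\rm out}-1)^2 .$$

The expressions squared outside the first sum are the *circuit residuals*. There are at most 2q of them. At a Boolean point they are integers. Moving every argument by at most β from a Boolean point changes each of them by at most 4β.

**The steering polynomial.** Let λ_e(o) be the literal on edge e, evaluated on the outputs. It is a coordinate of o or one minus a coordinate of o. Let ι_v be 1 if v is a start node and 0 otherwise. Define

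$$Q_i=\sum_{\text{nodes }v}\Bigl(y_v-\iota_v-\sum_{e\text{ into }v}y_e\Bigr)^2+\sum_{e=(u,v)}\Bigl[\lambda_e(o)^2(y_e-y_u)^2+(1-\lambda_e(o))^2y_e^2\Bigr].$$

**The cost.** Let B be a positive integer that bounds all the quantities |z_i(P_i − 1/100)| and |Q_i| over all assignments. Sums of absolute values of coefficients give such a bound. Put C = 1000UB and W_i = C^{U+1−i} for 0 ≤ i ≤ U. The cost is

$$\Phi=W_0\sum_{i=1}^U z_i(z_i-1)+\sum_{i=1}^U W_i\,z_i\Bigl(P_i-\frac1{100}\Bigr)+\sum_{i=1}^U Q_i . \tag{3}$$

This polynomial has degree at most six in N = 2MU variables, and it can be expanded in polynomial time. It is therefore a 6-ary cost.

### 5.2 Steering

The next lemma shows that minimizing Q_i computes the proposal and evaluates the test on it. It also shows that an input error β produces an error of order only β². This keeps errors from accumulating around cycles of the network.

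**Lemma 7.** Let s be a configuration, and fix o with ‖o_j − s_j‖_∞ ≤ β for all j ∈ Γ(i). Then Q_i, as a function of y, is a K-bowl. Its centre is within distance η of a 0/1 vector y^s that satisfies y^s_w = F_w(s) for every wire w.

*Proof.* Of the two terms belonging to an edge, call *active* the one whose coefficient equals 1 when o = s. Active coefficients lie in [1/4, 2], and inactive ones are at most β².

The node terms and the active terms, taken with coefficient 1, sum to ‖Ly − ι‖², where ι is zero on edge coordinates. Here L = Id − A, and A is the adjacency matrix of an acyclic graph on the q coordinates. In this graph each non-sink node points to its true outgoing edge, and each edge points to its head.

Every coordinate has at most one successor, so L⁻¹ = Σ_k A^k has entries in {0,1}. Thus ‖L⁻¹‖ ≤ q. The vector y^s = L⁻¹ι is the indicator of the computation paths, and so y^s_w = F_w(s).

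Let G be the matrix of the quadratic part of Q_i. Then G ⪰ LᵀL/4, so its eigenvalues are at least 1/(4q²) = 1/K. Its trace is at most 7q ≤ K.

At y^s, the expressions squared in the node terms and the active terms vanish. Each of the at most q inactive terms contributes a vector of norm at most √2·β² to ½∇Q_i(y^s). Hence the centre y\* satisfies

$$\|y^*-y^s\|=\bigl\|G^{-1}\cdot\tfrac12\nabla Q_i(y^s)\bigr\|\le 4q^2\cdot 2q\beta^2=\eta .$$

Finally, ‖y\*‖ ≤ √q + η ≤ K. ∎

### 5.3 Decoding

Fix an assignment. Call a unit *settled* if fewer than M/25 of its variables have a flip that decreases Φ.

**Lemma 8.** If unit i is settled, then z_i ∈ {0,1}. Moreover, z_i = 1 implies P_i < 1/50, and z_i = 0 implies P_i ≥ 1/200.

*Proof.* The cost depends on the flag variables of i only through z_i. If z_i ≥ 1, at least M/2 of them can lower z_i by one. If z_i ≤ 0, at least M/2 of them can raise it by one. Since i is settled, the step in question does not decrease Φ.

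If z_i ∉ {0,1}, the step decreases the first part of (3) by at least 2W₀. The other 2U terms change in total by at most 4UB·W₀/C = W₀/250. This is a contradiction.

So the step toggles z_i between 0 and 1, and the first part of (3) is unchanged. Tests read only earlier units, so P_j is unchanged for all j ≤ i. The i-th term of the second sum changes by W_i(P_i − 1/100) when z_i is raised, and by the negative of this when z_i is lowered. Every other term that changes has weight at most W_i/C, and together these change by at most W_i/250. Both bounds follow. ∎

Define a configuration s as follows. If z_i = 1, unit i is on, and its label is obtained by rounding the label coordinates of y_i to {0,1}. Otherwise unit i is off.

For every real a we have dist(a,{0,1}) ≤ 2|a² − a|. So if i is settled and on, then P_i < 1/50 forces every wire coordinate of y_i to be within β of {0,1}. If i is settled and off, then o_i = 0. In both cases,

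$$\|o_i-s_i\|_\infty\le\beta\qquad\text{for every settled unit } i. \tag{4}$$

**Lemma 9.** If i and all units in Γ(i) are settled, then i is stable in s.

*Proof.* Suppose first that z_i = 1. Each circuit residual has absolute value less than 1/7. Round the wire coordinates and replace o by s. By (4) and the remark before it, each residual changes by at most 4β. It becomes an integer, and hence zero. The rounded wires are therefore an accepting run of the test on the label of i.

Now suppose that z_i = 0. Then o_i = 0 whatever the register of i contains, and the term containing P_i vanishes. So the register affects Φ only through Q_i, with o fixed. By (4), Lemma 7 applies. Since i is settled, Lemma 6(b) with t = 1 shows that y_i is within η of the centre of Q_i. Hence

$$\|y_i-y^s\|\le2\eta\le0.016\,\beta .$$

If the test accepted the proposal, all circuit residuals would vanish at (y^s, s). We would then have

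$$P_i\le 4\beta^{-2}\|y_i-y^s\|^2+2q(4\beta)^2\le 0.0011+32q\beta^2<\frac1{200},$$

contrary to Lemma 8. So the test rejects the proposal, and i is stable. ∎

Put ε = ε₀/(50(Δ+1)). If at most εN = 2εMU variables have an improving flip, then at most 50εU units are unsettled. Each of them is read by at most Δ units. By Lemma 9, at most 50(Δ+1)εU = ε₀U units are unstable in s. Proposition 5 now yields a solution of I. This proves Theorem 1. ∎

## 6. Proof of Theorem 2

Let Φ be the 6-ary cost constructed above, with its N variables written as bits.

**(a)** Take a min(ε,δ)-expander of degree d whose right vertices are the variables. The players are its N left vertices. Each player chooses one bit for each incident edge, so m = 2^d. Each variable takes the parity of the bits on its edges. The common cost is Φ of the resulting assignment, and it is 6d-ary.

By changing one bit, a player can flip any one adjacent variable and nothing else. So no best-responding player is adjacent to a variable with an improving flip. If at least δN players best-respond, expansion shows that fewer than εN variables have an improving flip. The assignment then yields a solution of I.

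**(b)** We use the gadget of [1, Lemma 2]. For every m ≥ 2 there are a constant p and a function g : [m]^p → {0,1} with the following property: every input has a coordinate such that every change of that coordinate changes g.

Replace each variable by p players, and let its value be g of their actions. The resulting cost is 6p-ary. Each variable with an improving flip has a worst-responding player in its group. Hence ε_m = ε/p suffices. ∎

## 7. Proof of Theorem 3

We first build a cost on a single register to which Lemma 6 applies at every non-solution. We then let each player perturb many register variables at once. A central limit theorem shows that her current action ranks essentially no better than a random one.

### 7.1 A chain of bowls

Put q = n and K = 16n. Let c be a cut that is not a solution, and let i be the coordinate in which c and S(c) differ. Define

$$Q_c(y)=\tfrac14\bigl(y_i-S(c)_i\bigr)^2+16\sum_{l\ne i}\bigl(y_l-S(c)_l\bigr)^2 .$$

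This is a K-bowl with centre S(c). Call c *active* at y if Q_c(y) ≤ 1, and put

$$\Psi(y)=\min\Bigl(\{\|y\|^2\}\cup\{Q_c(y)-2V(c)-2:\ c\text{ active at }y\}\Bigr).$$

Let ŷ be the rounding of y to {0,1}^n. Every active cut is within Hamming distance one of ŷ, so Ψ is computable in polynomial time.

**Lemma 10.** If ŷ is not a solution, there is a K-bowl Q with centre y\* such that ‖y − y\*‖ ≥ 1/8, and such that Q(y′) < Q(y) implies Ψ(y′) < Ψ(y).

*Proof.* Let Q be the bowl, ‖·‖² or Q_c, that attains the minimum at y. Decreasing Q_c keeps c active, so the implication holds.

The centre y\* is a cut, namely 0^n or S(c). Suppose that ‖y − y\*‖ < 1/8. Then y\* = ŷ is not a solution, and Q_{y\*}(y) ≤ ¼(9/8)² + 16/64 < 1. So y\* is active and contributes a value below −2V(y\*) − 1.

This value is negative, and if y\* = S(c) it is below −2V(c) − 2. In either case it is smaller than the value contributed by Q, a contradiction. ∎

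### 7.2 Two probabilistic lemmas

**Lemma 11.** For every ζ > 0 there are d and φ : ℤ_m^d → {±1} with the following property. For every v, and uniformly random w ∈ ℤ_m^d, the vector (φ(v+bw))_{b=1,…,m−1} is within total variation distance ζ of uniform.

*Proof.* Choose φ at random. Fix v and a sign pattern, and let X be the fraction of w that produce this pattern.

For b ≠ 0 in ℤ_m, the vector bw takes any given value with probability at most 2^{−d}. So the points v + bw are distinct for all but an m²2^{−d} fraction of w. This gives |E X − 2^{1−m}| ≤ m²2^{−d}.

Changing φ at a point u changes X by at most p_u = Pr_w[u = v + bw for some b ≠ 0]. We have p_u ≤ m2^{−d} and Σ p_u ≤ m, so Σ p_u² ≤ m²2^{−d}. McDiarmid's inequality [11] gives

$$\Pr\bigl[|X-\mathbb EX|>\zeta2^{-m}\bigr]\le2\exp\bigl(-2\zeta^24^{-m}2^d/m^2\bigr).$$

For large d, a union bound over the m^d·2^{m−1} choices of v and pattern completes the proof. ∎

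**Lemma 12.** There is t = t(m,r,δ) with the following property. Let (f,x) be a random pair in ℝ × {±1} with Ef² = 1, Ef⁴ ≤ 3 and E xf ≥ −1/t. Let σ₁,…,σ_{m−1} be uniform signs, independent of each other and of (f,x). Let (Z₀,…,Z_{m−1}) be the sum of t independent copies of f·(x,σ₁,…,σ_{m−1}). Then

$$\Pr[\text{fewer than } r \text{ indices } b\ne0 \text{ satisfy } Z_b\le Z_0-1]\le \frac rm+\frac\delta2 .$$

*Proof.* Otherwise choose a counterexample for every t, and let μ_t be its value of E xf. Along a subsequence, √t·μ_t converges to some λ ∈ [0,∞].

If λ = ∞, each (Z₀ − Z_b)/√t has variance at most 2 and mean tending to infinity. The probability then tends to 0.

If λ < ∞, then μ_t → 0. The covariance matrix of a summand is diag(1−μ_t², 1, …, 1), and its fourth moments are bounded. By Lyapunov's central limit theorem, (Z₀−1, Z₁, …, Z_{m−1})/√t converges in law to a Gaussian with identity covariance and mean (λ,0,…,0). Ties have probability zero in the limit. So our probability tends to the probability that coordinate 0 of this Gaussian is among its r smallest. That probability equals r/m when λ = 0 and is nonincreasing in λ.

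Both cases contradict the choice of the counterexamples. ∎

### 7.3 The game

Take t from Lemma 12. Take d and φ from Lemma 11 with ζ = δ/(8t). These do not depend on the instance. Use a register with R = 161t²nK² and polynomial length M ≥ max(tRK, 8t²/δ).

There is one player for each tuple

$$p=((j_1,w_1),\dots,(j_t,w_t))\in([M]\times\mathbb Z_m^d)^t,$$

and she chooses a_p ∈ ℤ_m. A profile determines

$$v_j=\sum_p a_p\sum_{l:\,j_l=j}w_l\in\mathbb Z_m^d,\qquad x_j=\varphi(v_j).$$

The common cost is Ψ(y(x)). The game has polynomially many players, and a circuit for the cost can be built in polynomial time.

Fix a profile and suppose that the rounding of y(x) is not a solution. Apply Lemma 6, with η = 1/8, to the bowl of Lemma 10. This gives numbers f_j with E x_j f_j ≥ −1/t.

Choose a player uniformly at random, and put

$$Z_b=\sum_{l=1}^t f_{j_l}\,\varphi(v_{j_l}+bw_l)\qquad(b\in\mathbb Z_m).$$

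Her indices j_l are distinct except with probability at most t²/M ≤ δ/8. When they are distinct, adding b to her action changes x to a vector x′ that differs from x in at most t places, and Σ_j (x_j − x′_j)f_j = Z₀ − Z_b. By Lemmas 6(a) and 10, this deviation is strictly improving whenever Z_b ≤ Z₀ − 1.

By Lemma 11, the law of (Z_b) is within total variation distance tζ = δ/8 of the law in Lemma 12, taken with (f,x) = (f_j,x_j) for uniformly random j. So the fraction of players who play a top-r response is at most

$$\frac rm+\frac\delta2+\frac\delta8+\frac\delta8<\frac rm+\delta .$$

Hence, in any profile that reaches the fraction r/m + δ, rounding y(x) gives a solution of I. ∎
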